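# Unitary ensembles with a non-analytic potential: Airy and Painlevé asymptotics at edge and singular points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the local eigenvalue statistics of the unitary ensemble with weight $e^{-NV}$, where $V$ is locally Hölder continuous. Suppose that the equilibrium measure has order $\alpha$ at a point of its support, and that $V$ is $C^\beta$ near that point for some $\beta>\max\{1,\alpha\}$. Combining a double scaling limit with a $\bar\partial$-problem, we show that the correlation kernel has a limit depending only on $\alpha$ and one real parameter. It is the Airy kernel for $\alpha=3/2$ and the Painlevé II kernel for $\alpha=3$. Nothing is assumed about the rest of the support. In particular, Tracy–Widom asymptotics hold at a regular right edge if $\beta>3/2$, and can fail if $\beta=3/2$. We also obtain the sine kernel almost everywhere whenever $V'\in L^p_{\rm loc}$ for some $p>1$.

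**Contents.** 1. Introduction. 2. Equilibrium measure. 3. Asymptotics at points of finite order. 4. Asymptotics at almost every point. Appendix A. A model for Cases I and II.

## 1. Introduction

This paper deals with the local statistics, as $n,N\to\infty$, of the eigenvalue distribution of a unitary ensemble,

$$
\frac1{Z_{n,N}}\prod_{i<j}|x_i-x_j|^2\prod_{j=1}^n e^{-NV(x_j)}\,dx_j. \tag{1.1}
$$

Throughout, a *potential* is a locally Hölder continuous function $V:\mathbb R\to\mathbb R$ with $V(x)/\log(1+x^2)\to\infty$ as $|x|\to\infty$. The process (1.1) is determinantal with kernel

$$
K_{n,N}(x,y)=e^{-N(V(x)+V(y))/2}\sum_{j=0}^{n-1}P_j(x)P_j(y),
$$

where the $P_j$ are the orthonormal polynomials for $e^{-NV}$. Universality predicts that its scaling limit at a point is determined by the way the limiting density vanishes there.

We first recall the results at regular points. Pastur and Shcherbina obtained the sine kernel in the bulk for sufficiently smooth $V$ [15]. Deift, Kriecherbauer, McLaughlin, Venakides and Zhou gave the Riemann–Hilbert analysis for real analytic $V$ [10]. In 2008, McLaughlin and Miller used the $\bar\partial$-steepest descent method to prove bulk and edge universality when $V$ has two Lipschitz derivatives and a regular equilibrium measure [14]. Levin and Lubinsky proved bulk universality where $V'$ and the limiting density are continuous [12]. At the soft edge they reduced the problem, for a class of varying weights, to the asymptotics on the diagonal [13]. Bourgade, Erdős and Yau proved edge universality for log-gases with regular one-cut $C^4$ potentials [4].

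Painlevé transcendents appear at singular points. Bleher and Its found the Painlevé II kernel at a quadratic zero of the density for a quartic potential [3], and Claeys and Kuijlaars extended this to real analytic potentials [7]. Singular edges of analytic potentials were studied by Claeys and Vanlessen [8] and by Claeys, Its and Krasovsky [6]. For non-analytic potentials, the closest result we know is due to Shcherbina [17]. It treats a quadratic zero at the centre of a one-interval support, for even potentials with several derivatives near that interval.

To our knowledge, two questions have remained open. Does universality hold at general singular points of non-analytic potentials? How much smoothness does it need, even at a regular edge? We answer the first at all points of finite order, and find the exact Hölder threshold at every type of edge.

Our study of singular points was prompted by Wang and Fan's analysis of the transition regions of the defocusing Schrödinger equation [19]. There two stationary points merge at a point where a non-analytic reflection coefficient can have modulus one. A double scaling extracts a cubic phase, which gives a Painlevé II model, and the lack of analyticity is left to a $\bar\partial$-problem. For (1.1) the corresponding oscillatory factor is $\exp(2\pi iN\int^x\psi)$, where $\psi$ is the limiting density, and zeros of $\psi$ are its degenerate stationary points. Our proof also has a double scaling and a $\bar\partial$-problem, which here corrects a cutoff. We solve the $\bar\partial$-problem by Hörmander's estimate, so that no global parametrix is needed.

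### 1.1. Main results

Write $\langle z\rangle=(1+|z|^2)^{1/2}$. The equilibrium measure $\mu$ is the probability measure minimizing $\iint\log|x-y|^{-1}d\mu\,d\mu+\int V\,d\mu$. For a suitable constant $\ell$, the functions

$$
U(z)=\int\log|z-y|\,d\mu(y)+\ell,\qquad \varphi=V-2U
$$

satisfy $\varphi\ge0$ on $\mathbb R$ and $\varphi=0$ on $\operatorname{supp}\mu$. The *order* of $x_0\in\operatorname{supp}\mu$ is

$$
\alpha(x_0)=\liminf_{r\downarrow0}\frac{\log\mu([x_0-r,x_0+r])}{\log r}.
$$

We distinguish two cases. Powers have their principal values, $s$ is real, and $s=0$ if $\alpha=1$.

- **Case I** (interior points). Here $\alpha\in\{1,3,5,\dots\}$, $\Gamma=\mathbb R$, $\kappa=1$, and
$$v_s(z)=\operatorname{sgn}(\operatorname{Im}z)\,\operatorname{Im}\big(z^\alpha/\alpha+sz\big).$$
- **Case II** (edge points). Here $\alpha\in\{\frac32,\frac72,\frac{11}2,\dots\}$, $\Gamma=(-\infty,0]$, $\kappa=\frac12$, and
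$$v_s(z)=\operatorname{Re}\big(-z^\alpha/\alpha+sz^{1/2}\big).$$

Let $\mathcal E_M$ be the set of entire functions with $|f(z)|\le C_f\langle z\rangle^Me^{v_s(z)}$ on $\mathbb C$, and put

$$
\mathcal H_{\alpha,s}=L^2(\mathbb R)\cap\bigcup_M\mathcal E_M .
$$

By Proposition A.1 this is a closed subspace of $L^2(\mathbb R)$ with a reproducing kernel $\mathbb K_{\alpha,s}$.

We say that $x_0$ *has type $\alpha$* if, near $x_0$, the measure $\mu$ has a density $\psi$ vanishing off $x_0+\Gamma$, and for some $c>0$

$$
\psi(x_0+x)=(c+o(1))|x|^{\alpha-1},\qquad x\to0,\ x\in\Gamma. \tag{1.2}
$$

In Case II we also require

$$
\varphi(x_0+x)=(2\pi c/\alpha+o(1))\,x^\alpha,\qquad x\downarrow0. \tag{1.3}
$$

**Theorem 1.1.** *Let $V$ be a potential and $x_0\in\operatorname{supp}\mu$.*

*(a) Suppose that $V$ is $C^\beta$ near $x_0$ with $\beta>\max\{1,\alpha(x_0)\}$. Then, possibly after a reflection about $x_0$, the point $x_0$ has type $\alpha=\alpha(x_0)$ in Case I or Case II.*

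*(b) Suppose that $x_0$ has type $\alpha$, and put $\varepsilon=(\pi cN)^{-1/\alpha}$. There are constants $w_\pm>0$, depending only on $V$ and $x_0$, with the following property. Let $n,N\to\infty$ with $(n-N)\varepsilon^\kappa\to t\in\mathbb R$, where $t=0$ if $\alpha=1$. Put $s=w_\pm t$ for $\pm t\ge0$. Then*

$$
\varepsilon K_{n,N}(x_0+\varepsilon x,\,x_0+\varepsilon y)\longrightarrow\mathbb K_{\alpha,s}(x,y) \tag{1.4}
$$

*locally uniformly on $\mathbb R^2$.*

*(c) The first three limits are*

$$
\mathbb K_{1,0}(x,y)=\frac{\sin(x-y)}{\pi(x-y)},\qquad
\mathbb K_{3/2,s}(x,y)=K^{\rm Ai}(x-s,y-s),
$$

$$
\mathbb K_{3,s}(x,y)=4^{-1/3}K^{\rm PII}\big(4^{-1/3}x,\,4^{-1/3}y;\,4^{1/3}s\big).
$$

*Here $K^{\rm Ai}$ is the Airy kernel and $K^{\rm PII}$ is the Hastings–McLeod Painlevé II kernel (A.2).*

**Theorem 1.2.** *Let $x_0=\max\operatorname{supp}\mu$ satisfy the hypothesis of Theorem 1.1(a), and let $\varphi>0$ on $(x_0,\infty)$. In the limit of Theorem 1.1(b),*

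$$
\mathbb P\big(\max_jx_j\le x_0+\varepsilon\xi\big)\longrightarrow\det(I-\mathbb K_{\alpha,s})_{L^2(\xi,\infty)},\qquad \xi\in\mathbb R. \tag{1.5}
$$

*The condition $\beta>\alpha$ is sharp. The potential $V+\Lambda(x-x_0)_+^\alpha$ is $C^\alpha$ near $x_0$ and has the same equilibrium measure, but for large $\Lambda$ both (1.4) and (1.5) fail for it when $n=N$.*

**Theorem 1.3.** *Let $V$ be a locally absolutely continuous potential with $V'\in L^p_{\rm loc}$, where $1<p<\infty$. Then $\mu$ has a density $\psi\in L^p$, and for $\mu$-almost every $x_0$,*

$$
\frac1{n\psi(x_0)}K_{n,n}\Big(x_0+\frac{x}{n\psi(x_0)},\,x_0+\frac{y}{n\psi(x_0)}\Big)\longrightarrow\frac{\sin\pi(x-y)}{\pi(x-y)}
$$

*locally uniformly on $\mathbb R^2$.*

**Remark 1.4.** The support may have infinitely many components and other singular points. For $V\in C^\infty$, Theorem 1.1 covers every point of finite order. Part (b) needs no derivative of $V$ at all. Theorem 1.3 covers all locally Lipschitz potentials. We do not obtain rates of convergence, and we do not treat points of infinite order or points outside the support.

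**Remark 1.5.** Let $V\in C^\beta$ be convex, with $\beta>3/2$. Then the support is an interval $[a,b]$, and [16, Chapter IV]

$$
\psi(x)=\frac{\sqrt{(b-x)(x-a)}}{2\pi^2}\int_a^b\frac{V'(x)-V'(y)}{x-y}\frac{dy}{\sqrt{(b-y)(y-a)}}.
$$

The integral is bounded below near $b$ by a positive constant, so $\alpha(b)\le3/2$. Also $\varphi$ is strictly convex, hence positive, on $(b,\infty)$. Thus the Tracy–Widom law holds for every such $V$.

### 1.2. Plan of the proof

In Section 2 we collect properties of the equilibrium measure and prove Theorem 1.1(a), using a local form of the quadratic identity familiar from [9].

In Section 3 we prove Theorems 1.1(b) and 1.2. We first replace the equilibrium measure of mass $\tau=n/N$ by a signed measure whose support does not move near $x_0$. Signed measures were used for this purpose in [7], and the dependence on the mass goes back to Buyarov and Rakhmanov [5]. We then rescale the space of weighted polynomials and compare it with the model in both directions:

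$$
\mu\ \xrightarrow{\ \text{modifying}\ }\ \widehat\mu_\tau\ \xrightarrow{\ \text{double scaling}\ }\ \mathcal P_n\
\begin{array}{c}\xrightarrow{\ \text{normal families}\ }\\[-4pt] \xleftarrow[\ \ \bar\partial\text{-problem}\ \ ]{}\end{array}\ \mathcal H_{\alpha,s}.
$$

Normal families of reproducing kernels were used in [12, 13]. Hörmander's estimate is a standard tool for polynomial Bergman kernels in the complex setting [1, 2]. On the real line it loses powers of $\langle z\rangle$. We recover them by showing that functions with any prescribed polynomial decay are dense in the model space.

Section 4 proves Theorem 1.3. Appendix A treats the model and proves Theorem 1.1(c).

## 2. Equilibrium measure

### 2.1. Logarithmic potentials

We use the following standard fact [16, Chapter I]. For each $\tau>0$ there are a unique compactly supported positive measure $\mu_\tau$ on $\mathbb R$ of mass $\tau$ and a constant $\ell_\tau$ such that $U_\tau(z)=\int\log|z-y|\,d\mu_\tau+\ell_\tau$ is continuous on $\mathbb C$ and

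$$
2U_\tau\le V\ \text{ on }\mathbb R,\qquad 2U_\tau=V\ \text{ on }\operatorname{supp}\mu_\tau .
$$

We have $\mu_1=\mu$. For $v$ subharmonic on $\mathbb C$, the maximum principle gives

$$
v\le\tau\log\langle z\rangle+O(1),\quad 2v\le V\text{ on }\operatorname{supp}\mu_\tau\quad\Longrightarrow\quad v\le U_\tau. \tag{2.1}
$$

Hence $U_\tau(z)$ is nondecreasing and concave in $\tau$. Let $\Pi_h(y)=h/(\pi(y^2+h^2))$ be the Poisson kernel. For $h>0$, $\operatorname{Im}z\ge0$ and $x\in\mathbb R$,

$$
U_\tau(z+ih)=\int\Pi_h(y)\,U_\tau(z+y)\,dy, \tag{2.2}
$$

$$
2\big(U_\tau(x+ih)-U_\tau(x)\big)=\int\log\Big(1+\frac{h^2}{(x-y)^2}\Big)d\mu_\tau(y)\ge(\log2)\,\mu_\tau([x-h,x+h]). \tag{2.3}
$$

**Lemma 2.1.** *For $\tau\in[\frac12,2]$ the supports of $\mu_\tau$ lie in a fixed compact set. There are $C$ and $\gamma\in(0,\frac12]$ such that $|U_\tau(z)-U_\tau(z')|\le C|z-z'|^\gamma$ on $\mathbb C$, and $\mu_\tau(I)\le C|I|^\gamma$ for all intervals $I$.*

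*Proof.* The supports lie in the compact set $\{2U_2=V\}$. Together with $U_{1/2}\le U_\tau\le U_2$, this gives $U_\tau=\tau\log\langle z\rangle+O(1)$ uniformly.

Let $\gamma\le\frac12$ be a Hölder exponent of $V$ on the $1$-neighbourhood of that set. For real $|h|\le1$, apply (2.1) to $U_\tau(z+h)-C|h|^\gamma$. This gives $|U_\tau(z+h)-U_\tau(z)|\le C|h|^\gamma$. The same bound holds for $|h|>1$ by logarithmic growth. Now (2.2) controls vertical increments, and (2.3) bounds $\mu_\tau(I)$. ∎

### 2.2. Classification of the points of the support

*Proof of Theorem 1.1(a).* Take $x_0=0$. Decreasing $\beta$ slightly, assume that $b=\beta-1>0$ is not an integer. Let $\chi$ be a smooth cutoff, equal to $1$ near $0$ and supported where $V$ is $C^\beta$. Let $T$ be the Taylor polynomial of $V'/2$ at $0$ of degree $\lfloor b\rfloor$. Put

$$
e=\tfrac12\chi V'-T,\qquad m(z)=\int\frac{d\mu(y)}{z-y},\qquad R=m-T .
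$$

Fix an irrational $\vartheta\in(0,\min\{b,1\})$. For small $r$,

$$
|e(x)|\le Cr^b,\qquad |e(x)-e(y)|\le Cr^{b-\vartheta}|x-y|^\vartheta\qquad(|x|,|y|\le2r). \tag{2.4}
$$

The energy is stationary under $y\mapsto y+h\zeta(y)$ for smooth $\zeta$ supported in $\operatorname{supp}\chi$. Therefore

$$
\iint\frac{\zeta(x)-\zeta(y)}{x-y}\,d\mu\,d\mu=\int V'\zeta\,d\mu .
$$

Take $\zeta(y)=\chi(y)/(z-y)$ with $z\notin\mathbb R$. The left side is $m(z)^2$ plus a function of $z$ analytic near $0$. It follows that

$$
R(z)^2=A(z)+2\int\frac{e(y)\,d\mu(y)}{z-y}, \tag{2.5}
$$

where $A$ is analytic near $0$ and real on the real axis.

*Step 1: $R$ is bounded near $0$.* Subtracting $e(\operatorname{Re}z)$ from $e(y)$ in (2.5) gives

$$
|R(z)|^2\le C+C|R(z)|+C\int|z-y|^{\vartheta-1}d\mu(y).
$$

Suppose that $\mu(I)\le C|I|^a$ for intervals near $0$, as is true for $a=0$. If $a+\vartheta>1$, the integral is bounded and so is $R$. If $a+\vartheta<1$, then $|R(z)|\le C|\operatorname{Im}z|^{(a+\vartheta-1)/2}$, and on a smaller neighbourhood

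$$
\mu([x-h,x+h])\le2h|m(x+ih)|\le Ch^{a+\vartheta}.
$$

Finitely many iterations prove the claim. In particular, near $0$ the function $U$ is Lipschitz and $\mu$ has the density $\psi=-\pi^{-1}\operatorname{Im}R(x+i0)$.

*Step 2: expansion of $R^2$.* Suppose that $R(z)=O(|z|^a)$, where $0\le a<b$ and $a+b\notin\mathbb Z$. Then $\psi=O(|x|^a)$. Let $|z|=r$ be small and $z\notin\mathbb R$. Cauchy's formula on two half-discs gives

$$
\int_{|y|\le2r}\frac{d\mu(y)}{z-y}=R(z)-\frac1{2\pi i}\oint_{|\zeta|=2r}\frac{R(\zeta)}{\zeta-z}\,d\zeta=O(r^a).
$$

Subtracting $e(\operatorname{Re}z)$ again and using (2.4), we see that $|y|\le2r$ contributes $O(r^{a+b})$ to (2.5).

For $|y|>2r$, put $J=\lfloor a+b\rfloor$ and use

$$
\frac1{z-y}=-\sum_{j=0}^J\frac{z^j}{y^{j+1}}+O\big(r^{J+1}|y|^{-J-2}\big).
$$

The remainder contributes $O(r^{a+b})$. The integrals $\int e(y)y^{-j-1}d\mu$ converge absolutely for $j\le J$, and their parts over $|y|\le2r$ are $O(r^{a+b-j})$. Thus $R^2$ equals a real polynomial of degree at most $J$, up to $O(|z|^{a+b})$.

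If this polynomial is zero, then $R=O(|z|^{(a+b)/2})$, and we repeat the argument, lowering the new exponent slightly if necessary. If it were always zero, we would get $\mu([-r,r])=O(r^{1+a})$ for all $a<b$, contrary to $\alpha(0)<\beta$. Hence, in the upper half-plane,

$$
R(z)=(\lambda+o(1))\,z^{d/2},\qquad \lambda^2\in\mathbb R\setminus\{0\},
$$

for an integer $d$ with $0\le d<2b$.

*Step 3: signs.* Since $e(x)=o(|x|^{d/2})$, for almost every small $x$ we have

$$
-\tfrac12\varphi'(x)-i\pi\psi(x)=R(x+i0)-e(x)=(\lambda+o(1))(x+i0)^{d/2}.
$$

Also $\varphi'\psi=0$ almost everywhere. On each side of $0$ the main term is either real or purely imaginary. On a real side $\psi=0$, and on an imaginary side $\psi\sim\pi^{-1}|\lambda||x|^{d/2}$.

If $d$ is even, the two sides are of the same kind. They are imaginary because $0\in\operatorname{supp}\mu$, and $\psi\ge0$ forces $d/2$ to be even. This is Case I with $\alpha=1+d/2$.

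If $d$ is odd, reflect so that $x>0$ is the real side. Then $\varphi\ge0=\varphi(0)$ forces $\lambda<0$, and $\psi\ge0$ forces $\sin(\pi d/2)>0$. So $d\equiv1\pmod 4$, and (1.2), (1.3) hold with $\alpha=1+d/2$ and $c=|\lambda|/\pi$. This is Case II. ∎

## 3. Asymptotics at points of finite order

In this section $x_0=0$ has type $\alpha$. We write $g_E$ for the Green function of $\mathbb C\setminus E$ with pole at infinity. The Riesz measure of a function $u$ is $(2\pi)^{-1}\Delta u$.

### 3.1. Modifications to the equilibrium measure

Fix $\delta>0$ so small that, on $[-2\delta,2\delta]$, the density $\psi$ exists and vanishes off $\Gamma$, and (1.2), (1.3) hold up to a factor $2$. Put

$$
H=\frac1\delta\int_\delta^{2\delta}g_{\Gamma\cap[-r,r]}\,dr .
$$

Then $H=0$ on $\Gamma\cap[-\delta,\delta]$, and $0\le H\le C\min\{|z|^\kappa,\log(2+|z|)\}$. Its Riesz measure $\eta$ is a probability measure on $\Gamma\cap[-2\delta,2\delta]$ with density $O(|x|^{\kappa-1})$.

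**Proposition 3.1.** *For $\tau\ne1$ close to $1$ there are functions $D_\tau$, with $0\le D_\tau\le H$, such that $\widehat U_\tau=U+(\tau-1)D_\tau$ has the following properties, uniformly in $\tau$.*

1. *$\widehat U_\tau$ is Hölder continuous. Up to a constant, it is the logarithmic potential of a real measure $\widehat\mu_\tau$ of mass $\tau$ on a fixed compact subset of $\mathbb R$. Outside $[-\delta/2,\delta/2]$ this measure is positive and satisfies $\widehat\mu_\tau(I)\le C|I|^\gamma$.*
2. *$V=2\widehat U_\tau$ on $\operatorname{supp}\widehat\mu_\tau$ and on $\Gamma\cap[-\delta,\delta]$. Moreover $V\ge2\widehat U_\tau$ on $\mathbb R$, except possibly on $(0,\delta)$ in Case II.*
3. *$\widehat U_\tau$ is harmonic in $\{|z|<\delta\}\setminus\Gamma$. In the upper half of this disc,*
$$
D_\tau=\operatorname{Im}\big(z\,d_\tau(z)\big)\ \text{ in Case I},\qquad D_\tau=\operatorname{Re}\big(z^{1/2}d_\tau(z)\big)\ \text{ in Case II}.
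$$
*The functions $d_\tau$ are analytic and locally uniformly bounded in the disc, and real on the real axis. The limits $w_\pm=\lim_{\tau\to1\pm}d_\tau(0)$ exist and are positive.*

*Proof.* Let

$$
\sigma=c_1\big(\eta|_{[-\delta/4,\delta/4]}-c_2\,dx|_{[-\delta/2,-\delta/4]}\big),
$$

where $c_2$ makes the total mass zero. For small $c_1>0$ we have $\mu+\sigma\ge c_3\eta$ with $c_3>0$. The function $U^\sigma=\int\log|z-y|\,d\sigma$ is bounded and Hölder continuous.

Define the potential $\widetilde V=V+2U^\sigma+h$, where $h=0$ in Case I and $h(x)=(x(\delta-x))_+^{1/2}$ in Case II. Let $\widetilde\mu_\tau,\widetilde U_\tau$ be its equilibrium data. By uniqueness, $\widetilde\mu_1=\mu+\sigma$ and $\widetilde U_1=U+U^\sigma$. Set

$$
D_\tau=\frac{\widetilde U_\tau-\widetilde U_1}{\tau-1}\ge0 .
$$

Then $\widehat U_\tau=\widetilde U_\tau-U^\sigma$ and $\widehat\mu_\tau=\widetilde\mu_\tau-\sigma$. Property 1 follows from Lemma 2.1.

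If $1-c_3\le\tau<1$, the function $\widetilde U_1-(1-\tau)H$ is subharmonic, and (2.1) gives $D_\tau\le H$. If $\tau>1$, then $D_\tau$ vanishes on $\operatorname{supp}\widetilde\mu_1$, is subharmonic off this set, and equals $\log|z|+O(1)$ at infinity. Hence $D_\tau\le g_{\Gamma\cap[-2\delta,2\delta]}\le H$. In particular $D_\tau=0$ on $\Gamma\cap[-\delta,\delta]$.

In Case II, for $\tau$ close to $1$ and $0<x\le\delta$,

$$
\widetilde V-2\widetilde U_\tau\ge\varphi+h-C|\tau-1|x^{1/2}>0 .
$$

So $\operatorname{supp}\widetilde\mu_\tau$ misses $(0,\delta]$. Property 2 now follows in both cases from $V-2\widehat U_\tau=\widetilde V-2\widetilde U_\tau-h$.

The function $D_\tau$ is symmetric under conjugation, harmonic in $\{|z|<\delta\}\setminus\Gamma$, and zero on the part of $\Gamma$ in this disc. Schwarz reflection in the variable $z^\kappa$ gives the stated representation, and $D_\tau\le H$ gives the bounds.

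By concavity $D_\tau$ is monotone in $\tau$, so it has limits $D_\pm$ as $\tau\to1\pm$, and $d_\tau$ converges too. Each $D_\tau$ dominates the Green function of a fixed interval containing all the supports. Thus $D_\pm>0$ off the real axis, and Hopf's lemma in the variable $z^\kappa$ gives $w_\pm>0$. ∎

For $\tau=1$ we put $\widehat U_1=U$ and $D_1=d_1=0$. In the usual situation the constants $w_\pm$ are explicit.

**Lemma 3.2.** *Suppose that $S=\{\varphi=0\}$ is a finite union of intervals. Suppose also that $\mu$ dominates a positive multiple of Lebesgue measure near each point of $S$, with finitely many exceptions. Then $w_+=w_-=w$, where $g_S(iy)\sim w|y|$ as $y\to0$ in Case I, and $g_S(x)\sim wx^{1/2}$ as $x\downarrow0$ in Case II.*

*Proof.* The sets $S_\tau=\{\widetilde V=2\widetilde U_\tau\}$ increase with $\tau$, and $S_1=S$. The function $D_\tau\ge0$ is harmonic off the larger of $S$ and $S_\tau$. It vanishes on the smaller one and is subharmonic off it. So $D_\tau$ lies between $g_S$ and $g_{S_\tau}$.

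As $\tau\downarrow1$, the sets $S_\tau$ decrease to $S$. As $\tau\uparrow1$, they increase to $S$ minus at most finitely many points. To see this, repeat the proof of $D_\tau\le H$ with $H$ built on small intervals around a non-exceptional point. In both cases $g_{S_\tau}\to g_S$ off the real axis, so $D_\pm=g_S$. ∎

### 3.2. Transformation to a scaled space of entire functions

The Riesz measure of $v_s$ is

$$
d\nu=\pi^{-1}\big(|x|^{\alpha-1}+s\kappa|x|^{\kappa-1}\big)\mathbf 1_\Gamma\,dx .
$$

Call a sequence of continuous functions $u_n:\mathbb C\to\mathbb R$ *admissible with limit $v_s$* if the following hold.

- $u_n\to v_s$ locally uniformly.
- The Riesz measures $\nu_n$ are real measures on $\mathbb R$, positive outside a fixed compact set.
- For some $C,A,\gamma>0$ independent of $n$,

$$
|u_n(z)-u_n(z')|\le C\langle z\rangle^A|z-z'|^\gamma\qquad(|z-z'|\le1), \tag{3.1}
$$

$$
|\nu_n|([x-r,x+r])\le C\langle x\rangle^Ar^\gamma\qquad(0<r\le1). \tag{3.2}
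$$

For such a sequence, $\nu_n([-R,R])\to\nu([-R,R])$ for every $R$. Also $u_n$ varies by $O(1)$ on the disc of radius $\rho=\langle z\rangle^{-A/\gamma}$ about $z$. So every entire $f$ satisfies

$$
|f(z)|e^{-u_n(z)}\le C\rho^{-2}\int_{|\zeta-z|<\rho}|f|e^{-u_n}\,d^2\zeta . \tag{3.3}
$$

**Lemma 3.3.** *Let $\nu_n$ be compactly supported real measures on $\mathbb R$, positive outside a fixed compact set. Suppose that they satisfy (3.2) and converge to $\nu$ in total variation on compact sets. Then there are real polynomials $Q_n$ such that $u_n=\int\log|z-y|\,d\nu_n(y)-\operatorname{Re}Q_n$ is admissible with limit $v_s$.*

*Proof.* Fix an integer $J>A$. Put $k(z,y)=\log|z-y|$ for $|y|\le1$, and

$$
k(z,y)=\log\Big|1-\frac zy\Big|+\operatorname{Re}\sum_{j=1}^J\frac{z^j}{jy^j}\qquad(|y|>1).
$$

For $|y|>4\langle z\rangle$, both $k$ and $\nabla_zk$ are $O(\langle z\rangle^{J+1}|y|^{-J-1})$. For the other $y$ we use

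$$
\big|\log|z-y|-\log|z'-y|\big|\le C|z-z'|^{\gamma/2}\big(|z-y|^{-\gamma/2}+|z'-y|^{-\gamma/2}\big).
$$

By (3.2), the functions $\int k\,d\nu_n$ therefore satisfy (3.1) with exponent $\gamma/2$ and a larger $A$. They converge to $\int k\,d\nu$ off the real axis, and hence locally uniformly by equicontinuity.

The difference $v_s-\int k\,d\nu$ is harmonic on $\mathbb C$, symmetric, and of polynomial growth. So it equals $\operatorname{Re}Q$ for a real polynomial $Q$. Take $u_n=\int k\,d\nu_n+\operatorname{Re}Q$. ∎

Now let $n,N,\varepsilon,s$ be as in Theorem 1.1(b), and put $\tau=n/N$, which tends to $1$. We always take $n$ large. Define

$$
\varphi_n(x)=N\big(V-2\widehat U_\tau\big)(\varepsilon x)=N\varphi(\varepsilon x)-2(n-N)D_\tau(\varepsilon x). \tag{3.4}
$$

**Proposition 3.4.** *There are real polynomials $Q_n$ such that $u_n(z)=N\widehat U_\tau(\varepsilon z)-\operatorname{Re}Q_n(z)$ is admissible with limit $v_s$. Moreover,*

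$$
\varphi_n\ge-C\ \text{ on }\mathbb R,\qquad W_n:=2u_n+\varphi_n\to0\ \text{ locally uniformly on }\mathbb R. \tag{3.5}
$$

*Proof.* Let $\nu_n(E)=N\widehat\mu_\tau(\varepsilon E)$. On $|x|\le3\delta/(4\varepsilon)$ this measure is carried by $\Gamma$ and has density

$$
N\varepsilon\psi(\varepsilon x)+(n-N)\varepsilon^\kappa\,\frac\kappa\pi|x|^{\kappa-1}\big(d_\tau(0)+O(\varepsilon|x|)\big).
$$

Recall that $cN\varepsilon^\alpha=1/\pi$. The density is therefore $O(|x|^{\alpha-1}+|x|^{\kappa-1})$ and converges pointwise to that of $\nu$. It is nonnegative outside a fixed compact set, because either $\alpha>\kappa$ or $t=0$.

On $|x|>\delta/(2\varepsilon)$, the measure $\nu_n$ is positive and $\nu_n(I)\le CN|I|^\gamma$, while $N\le C|x|^\alpha$. So Lemma 3.3 applies.

By Proposition 3.1, $\varphi_n=0=v_s$ on $\Gamma\cap[-\delta/\varepsilon,\delta/\varepsilon]$. Also $\varphi_n\ge0$, except possibly on $(0,\delta/\varepsilon)$ in Case II. On that interval (3.4) gives

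$$
\varphi_n(x)\ge x^\alpha/\alpha-Cx^{1/2}, \tag{3.6}
$$

and $\varphi_n(x)\to2x^\alpha/\alpha-2sx^{1/2}=-2v_s(x)$ uniformly for bounded $x\ge0$. ∎

Introduce the Hilbert space

$$
\mathcal P_n=\{P(\varepsilon z)e^{-Q_n(z)}:\deg P<n\},\qquad \|f\|_n^2=\int_{\mathbb R}|f|^2e^{-W_n}dx ,
$$

and let $k_n$ be its reproducing kernel. Since $|f(x)|^2e^{-W_n(x)}=|P(\varepsilon x)|^2e^{-NV(\varepsilon x)}$,

$$
\varepsilon K_{n,N}(\varepsilon x,\varepsilon y)=k_n(x,y)\,e^{-(W_n(x)+W_n(y))/2}. \tag{3.7}
$$

### 3.3. Estimates near the critical point

We start with a global bound that loses a power of $N$.

**Lemma 3.5.** *Every $f\in\mathcal P_n$ satisfies $|f|^2e^{-2u_n}\le N^C\|f\|_n^2$ on $\mathbb C$.*

*Proof.* Let $P\neq0$ have degree less than $n$. The function $\log|P|-N\widehat U_\tau$ is subharmonic off $\operatorname{supp}\widehat\mu_\tau$ and tends to $-\infty$ at infinity. So it attains its maximum at a point $x_*$ of the support.

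Let $r=N^{-1/\gamma}$, where $\gamma$ is a Hölder exponent for both $\widehat U_\tau$ and $V$ near the supports. Then $|P|\le C|P(x_*)|$ on $|z-x_*|\le r$. By Cauchy's estimate, $|P|\ge\frac12|P(x_*)|$ on an interval of length $r/C$ about $x_*$. On that interval $NV=2N\widehat U_\tau(x_*)+O(1)$. Hence

$$
\max_{\mathbb C}|P|^2e^{-2N\widehat U_\tau}\le CN^{1/\gamma}\int|P|^2e^{-NV}dx .\qquad ∎
$$

The next lemma removes the loss near the origin.

**Lemma 3.6.** *Let $F\ge0$ be continuous on $|z|\le L$, with $\log F$ subharmonic in $\{|z|<L\}\setminus\Gamma$. Suppose that $\langle z\rangle F\le B$, where $B\ge1$, and that $\int_{\Gamma\cap[-L,L]}F\,dx\le1$. Then, with an absolute constant $C$,*

$$
F(z)\le\Big(1+\frac3{|\operatorname{Im}z|}\Big)B^{C(|z|/L)^\kappa},\qquad |z|<L. \tag{3.8}
$$

*In Case I, suppose instead that $\int_{-L}^LFe^{-\phi}dx\le1$ for a continuous $\phi\ge0$. Then (3.8) holds with the extra factor $\exp\int_{-L}^L\Pi_{|\operatorname{Im}z|}(x-\operatorname{Re}z)\phi(x)\,dx$.*

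*Proof.* In Case I, let $\operatorname{Im}z>0$ and let $\omega$ be harmonic measure at $z$ for the upper half-disc. The arc has measure at most $C|z|/L$. On the diameter, $\omega$ is dominated by the Poisson kernel and $\log F\le\log(1+Fe^{-\phi})+\phi$. Jensen's inequality gives

$$
\log F(z)\le\log\Big(1+\frac1{\operatorname{Im}z}\Big)+\int_{-L}^L\phi\,d\omega+C\frac{|z|}L\log B .
$$

The lower half-disc is treated in the same way.

In Case II, apply this inequality with $\phi=0$ to $|k|F(-k^2)$ on the upper half-disc of radius $L^{1/2}$. Its integral over the diameter is $\int_{-L}^0F\,dx$. At $k=iz^{1/2}$ we obtain (3.8), because $|z|^{-1/2}\le1+|\operatorname{Im}z|^{-1}$ and $|\operatorname{Im}z|\le2|z|^{1/2}\operatorname{Re}z^{1/2}$. ∎

**Proposition 3.7.** *There are $C$ and $M_0$, independent of $n$, such that*

$$
|f(z)|\le C\langle z\rangle^{M_0}e^{u_n(z)}\|f\|_n,\qquad f\in\mathcal P_n,\ z\in\mathbb C. \tag{3.9}
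$$

*Proof.* Let $\|f\|_n=1$, $F=|f|^2e^{-2u_n}$ and $L=\delta/\varepsilon\asymp N^{1/\alpha}$. By Proposition 3.1 and Lemma 3.5, Lemma 3.6 applies with $B=N^C$. It gives

$$
F(z)\le(1+o(1))\Big(1+\frac3{|\operatorname{Im}z|}\Big),\qquad|z|\le L^{1/2}. \tag{3.10}
$$

For $|z|\ge L^{1/2}$, Lemma 3.5 bounds $F$ by a fixed power of $\langle z\rangle$. Insert both bounds in (3.3), and use that $|\operatorname{Im}z|^{-1/2}$ is locally integrable. ∎

### 3.4. Analysis of a pure $\bar\partial$-problem

We use Hörmander's theorem in the following form [11, Theorem 4.4.2]. If $\Phi$ is subharmonic on $\mathbb C$ and $\int|g|^2e^{-\Phi}d^2z<\infty$, then $\bar\partial h=g$ has a solution with

$$
\int|h|^2e^{-\Phi}\langle z\rangle^{-4}d^2z\le\int|g|^2e^{-\Phi}d^2z. \tag{3.11}
$$

**Proposition 3.8.** *Let $u_n$ be any admissible sequence with limit $v_s$, and put $M_1=4+A/\gamma$. For every real $M$ the following hold for large $n$, with constants independent of $n$.*

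*(a) For each $f\in\mathcal E_M$ there are entire functions $f_n$, converging to $f$ locally uniformly, with $|f_n|\le C\langle z\rangle^{M+M_1}e^{u_n}$.*

*(b) There are entire functions $m_n$ with $m_n(0)=1$ and $|m_n|\le C\langle z\rangle^Me^{u_n}$.*

*Proof.* Given $a\in\mathbb R$, choose $R$ so large that $\nu_n\ge0$ outside $[-R,R]$ and $a+\nu([-R,R])>1$. Define

$$
\tfrac12\Phi_n=u_n-\int_{-R}^R\log|z-y|\,d\nu_n(y)+\big(a+\nu_n([-R,R])\big)\log\langle z\rangle .
$$

This function is subharmonic for large $n$. By (3.2), uniformly in $n$ and $z$,

$$
\Phi_n=2u_n+2a\log\langle z\rangle+O(1).
$$

Let $\chi$ be smooth, equal to $1$ on $|z|\le1$ and to $0$ on $|z|\ge2$.

(a) Take $a=M+2$. Choose $T_n\to\infty$ so slowly that $|u_n-v_s|\le1$ on $|z|\le2T_n$, and put $\chi_n(z)=\chi(z/T_n)$. Then

$$
\int|f\,\bar\partial\chi_n|^2e^{-\Phi_n}d^2z\le CT_n^{-4},\qquad\int|f\chi_n|^2e^{-\Phi_n}d^2z\le C .
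$$

Solve $\bar\partial h_n=f\,\bar\partial\chi_n$ by (3.11). The function $f_n=\chi_nf-h_n$ is entire. Since $h_n\to0$ in $L^2_{\rm loc}$, we have $f_n\to f$ locally uniformly. Moreover

$$
\int|f_n|^2e^{-2u_n}\langle z\rangle^{-2a-4}d^2z\le C .
$$

The pointwise bound follows from (3.3) and the Cauchy–Schwarz inequality.

(b) Take $a=M-3-A/\gamma$, and solve $\bar\partial h_n=\bar\partial\chi$ with the weight $\Phi_n+2\log|z|$. The right side of (3.11) is bounded. Near $0$ the function $h_n$ is analytic and $|h_n|^2|z|^{-2}$ is integrable, so $h_n(0)=0$. Then $m_n=\chi-h_n$ is entire, $m_n(0)=1$, and

$$
\int|m_n|^2e^{-2u_n}\langle z\rangle^{-2a-6}d^2z\le C .
$$

Apply (3.3) again. ∎

### 3.5. Proof of Theorem 1.1(b)

By Proposition 3.7 and Fatou's lemma, the following compactness property holds.

**(C)** Every sequence $f_n\in\mathcal P_n$ with bounded norms is locally bounded on $\mathbb C$, and all its subsequential limits lie in $\mathcal H_{\alpha,s}$.

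The rest of the proof uses only (C), the admissibility of $u_n$, and (3.5).

Let $f\in\mathcal E_{-M_1-1}$, and take $f_n$ from Proposition 3.8(a), so that $|f_n|\le C\langle z\rangle^{-1}e^{u_n}$. Since $\nu_n$ has total mass $n$, the entire function $f_ne^{Q_n}$ is $O(|z|^{n-1})$ at infinity. Hence $f_n\in\mathcal P_n$. By (3.5) we have $|f_n|^2e^{-W_n}\le C\langle x\rangle^{-2}$ on $\mathbb R$, and dominated convergence gives

$$
f_ne^{-W_n/2}\to f\quad\text{in }L^2(\mathbb R). \tag{3.12}
$$

Fix $y\in\mathbb C$ and put $g_n=k_n(\cdot,y)$. The quantity

$$
\|g_n\|_n^2=k_n(y,y)=\sup\{|h(y)|^2: h\in\mathcal P_n,\ \|h\|_n\le1\}
$$

is bounded by (C), locally uniformly in $y$. Let $g\in\mathcal H_{\alpha,s}$ be a subsequential limit of $g_n$. Along the subsequence, $g_ne^{-W_n/2}\to g$ weakly in $L^2(\mathbb R)$. With (3.12) this gives

$$
f(y)=\lim f_n(y)=\lim\int f_n\overline{g_n}\,e^{-W_n}dx=\int f\,\overline g\,dx .
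$$

By Proposition A.1 the functions $f$ considered here are dense in $\mathcal H_{\alpha,s}$. Therefore $g=\mathbb K_{\alpha,s}(\cdot,y)$, and $k_n\to\mathbb K_{\alpha,s}$ pointwise.

The functions $k_n(z,\bar y)$ are analytic and locally bounded on $\mathbb C^2$, so the convergence is locally uniform. Now (3.5) and (3.7) give (1.4). ∎

### 3.6. Proof of Theorem 1.2

By Theorem 1.1(a) we are in Case II. Put $\rho_n(x)=\varepsilon K_{n,N}(\varepsilon x,\varepsilon x)$. By (3.7) and (3.9),

$$
\rho_n(x)\le C\langle x\rangle^{2M_0}e^{-\varphi_n(x)} .
$$

For $0<x<\delta/\varepsilon$ we have (3.6). For $y\ge\delta$, the positivity and growth of $\varphi$ give $\varphi(y)\ge2c'\log(2+y)$ with $c'>0$. Since $D_\tau\le H$ and $n-N=o(N)$, (3.4) yields $\varphi_n(y/\varepsilon)\ge c'N\log(2+y)$. Consequently

$$
\lim_{T\to\infty}\limsup_{n\to\infty}\int_T^\infty\rho_n\,dx=0. \tag{3.13}
$$

On a bounded interval $(\xi,T)$, the gap probabilities converge by (1.4), the Fredholm series and Hadamard's inequality. The probability of finding a scaled eigenvalue beyond $T$ is at most the integral in (3.13). By Fatou's lemma, $\mathbb K_{\alpha,s}$ is trace class on $(\xi,\infty)$. Letting $T\to\infty$ proves (1.5).

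Now take $n=N$ and replace $V$ by $V+\Lambda x_+^\alpha$. This leaves $\mu$, $U$ and $u_n$ unchanged, and adds $\Lambda x_+^\alpha/(\pi c)$ to $\varphi_n$. The proofs of (3.10) and (3.13) still apply. From (3.10) and (3.3) we get, locally uniformly for $x>0$,

$$
\limsup_{n\to\infty}\rho_n(x)\le C\langle x\rangle^{C}e^{-\Lambda x^\alpha/(\pi c)},
$$

with $C$ independent of $\Lambda$. Hence $\limsup_n\int_1^\infty\rho_n\,dx$ tends to $0$ as $\Lambda\to\infty$, and so does $\limsup_n\mathbb P(\max_jx_j>\varepsilon)$.

On the other hand, $\mathcal H_{\alpha,0}$ contains a nonzero entire function. So $\int_1^\infty\mathbb K_{\alpha,0}(x,x)\,dx>0$ and $\det(I-\mathbb K_{\alpha,0})_{L^2(1,\infty)}<1$. Thus (1.4) and (1.5) fail for large $\Lambda$. ∎

## 4. Asymptotics at almost every point

In this section $V'\in L^p_{\rm loc}$ with $1<p<\infty$. Gaps of the support may now accumulate at the point under study.

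### 4.1. Estimates on the equilibrium measure

The following is an estimate of Lewy–Stampacchia type, as in the theory of obstacle problems.

**Lemma 4.1.** *The measure $\mu$ has a density $\psi\in L^p$. For almost every $x_0\in\operatorname{supp}\mu$,*

$$
\varphi(x_0+x)=o(|x|)\quad(x\to0),\qquad\int_{-1}^1\frac{\varphi(x_0+x)}{x^2}\,dx<\infty. \tag{4.1}
$$

*Proof.* Let $\chi\ge0$ be a smooth cutoff equal to $1$ within distance $1$ of the support. Let $g\in L^p$ be the Hilbert transform of $(\chi V)'$. Integrating $\partial_h\,\Pi_h*(\chi V)=-\Pi_h*g$ gives

$$
\Pi_h*(\chi V)(x)-(\chi V)(x)=-\frac1{2\pi}\int\log\Big(1+\frac{h^2}{(x-y)^2}\Big)g(y)\,dy .
$$

Fix $1<q<p$ and put $G=1+(\mathcal M|g|^q)^{1/q}\in L^p_{\rm loc}$, where $\mathcal M$ is the Hardy–Littlewood maximal operator. The right side above is at most $ChG(x')$ whenever $|x'-x|\le h$. This follows from Hölder's inequality on $|y-x|\le2h$ and a dyadic decomposition outside.

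Insert $2U=\chi V-\chi\varphi+2(1-\chi)U$ in (2.2). For $x\in\operatorname{supp}\mu$ and $|x'-x|\le h\le1$ we obtain

$$
2\big(U(x+ih)-U(x)\big)+\Pi_h*(\chi\varphi)(x)\le ChG(x').
$$

Both terms on the left are nonnegative. By (2.3), the first gives $\mu(I)\le C\int_IG\,dx$ for every interval with $|I|\le1$. So $\mu$ has a density $\psi\le CG$. Dividing the second by $h$ and letting $h\to0$ with $x'=x$, we see that the integral in (4.1) is finite wherever $G(x_0)<\infty$.

Finally, $U'$ is a multiple of the Hilbert transform of $\psi$. So $\varphi$ is locally absolutely continuous, and hence differentiable almost everywhere. On the support $\varphi$ attains its minimum, so its derivative vanishes wherever it exists. ∎

### 4.2. Proof of Theorem 1.3

For $\mu$-almost every $x_0$, (4.1) holds, $x_0$ is an $L^p$-Lebesgue point of $\psi$, and $c=\psi(x_0)>0$. Fix such a point and move it to $0$. Take $n=N$, $\alpha=1$, $s=0$ and $\varepsilon=(\pi cn)^{-1}$.

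The measures $d\nu_n=(\pi c)^{-1}\psi(\varepsilon x)\,dx$ are positive and converge to $dx/\pi$ in total variation on compact sets. Since $\int_{-r}^r\psi^p\,dx\le Cr$ for all $r>0$, Hölder's inequality gives

$$
\nu_n([x-r,x+r])\le C\langle x\rangle^{1/p}r^{1-1/p},\qquad r\le1 .
$$

Lemma 3.3 therefore provides an admissible sequence $u_n=nU(\varepsilon z)-\operatorname{Re}Q_n$ with limit $v_0=|\operatorname{Im}z|$. By (4.1), the functions $\varphi_n(x)=n\varphi(\varepsilon x)\ge0$ satisfy (3.5). Define $\mathcal P_n$ as before. Lemma 3.5 holds with the same proof. It remains to verify (C).

Let $\|f_n\|_n\le1$. Fix $\delta\in(0,1)$ and apply the second part of Lemma 3.6 with $L=\delta/\varepsilon$, $B=n^C$ and $\phi=\varphi_n$. Splitting the Poisson integral at $|x|=2|z|$ bounds it by $\theta(\delta)|z|$, where

$$
\theta(\delta)=C\sup_{0<|y|\le\delta}\frac{\varphi(y)}{|y|}+C\int_{-\delta}^\delta\frac{\varphi(y)}{y^2}\,dy .
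$$

Thus, on each compact set,

$$
|f_n|^2e^{-2u_n}\le(1+o(1))\Big(1+\frac3{|\operatorname{Im}z|}\Big)e^{\theta(\delta)|z|}.
$$

By (3.3), the sequence $f_n$ is locally bounded. By (4.1), $\theta(\delta)\to0$ as $\delta\to0$. So each limit $f$ satisfies $|f|^2e^{-2v_0}\le1+3/|\operatorname{Im}z|$. It lies in some $\mathcal E_M$ by (3.3), and in $L^2(\mathbb R)$ by Fatou's lemma.

This proves (C). Section 3.5 now gives (1.4) with the limit $\sin(x-y)/(\pi(x-y))$. Replacing $x,y$ by $\pi x,\pi y$ gives the theorem. ∎

## Appendix A. A model for Cases I and II

The next proposition uses only (3.3), Lemma 3.6 and Proposition 3.8.

**Proposition A.1.** *The space $\mathcal H_{\alpha,s}$ is a nonzero closed subspace of $L^2(\mathbb R)$ on which point evaluations are bounded. For every $M\ge1$, the set $\mathcal E_{-M}$ is a dense subspace of it.*

*Proof.* The constant sequence $v_s$ is admissible. Let $f\in\mathcal H_{\alpha,s}$ have norm $1$. Apply Lemma 3.6 to $|f|^2e^{-2v_s}$, with $B$ growing like a power of $L$, and let $L\to\infty$. This gives $|f|^2e^{-2v_s}\le1+3/|\operatorname{Im}z|$. By (3.3), there are $C$ and $M_2$ with

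$$
|f(z)|\le C\langle z\rangle^{M_2}e^{v_s(z)}\|f\|_{L^2(\mathbb R)},\qquad f\in\mathcal H_{\alpha,s}. \tag{A.1}
$$

This proves closedness and the boundedness of evaluations. Since $v_s$ is bounded above on $\mathbb R$, we have $\mathcal E_{-M}\subset\mathcal H_{\alpha,s}$. This subspace is nonzero by Proposition 3.8(b).

To prove density, let $\lambda_j\uparrow1$ and put $\eta_j=(1-\lambda_j^\alpha)^{1/\alpha}$. By homogeneity,

$$
v_s(z)=v_s(\lambda_jz)+v_{s_j}(\eta_jz),\qquad s_j=s(1-\lambda_j^\kappa)\eta_j^{-\kappa}.
$$

Here $s_j=O(|s|\eta_j^{\alpha-\kappa})\to0$, because either $\alpha>\kappa$ or $s=0$. So $v_{s_j}$ is admissible with limit $v_0$. Proposition 3.8(b) gives entire functions $m_j$ with

$$
m_j(0)=1,\qquad |m_j(z)|\le C\langle z\rangle^{-M-M_2}e^{v_{s_j}(z)} .
$$

For $f\in\mathcal H_{\alpha,s}$, put $f_j(z)=f(\lambda_jz)\,m_j(\eta_jz)$. Then $f_j\in\mathcal E_{-M}$ by (A.1). The factors $m_j(\eta_jx)$ are uniformly bounded on $\mathbb R$. They tend to $1$ pointwise, since the $m_j$ form a normal family and $\eta_j\to0$. As $f(\lambda_j\,\cdot)\to f$ in $L^2(\mathbb R)$, it follows that $f_j\to f$ in $L^2(\mathbb R)$. ∎

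We now recall the Painlevé II kernel from [3, 7]. Let $q$ be the Hastings–McLeod solution,

$$
q''=sq+2q^3,\qquad q(s)\sim\operatorname{Ai}(s)\quad(s\to+\infty).
$$

Let $(\Psi_1,\Psi_2)$ be the solution of

$$
\partial_\zeta\begin{pmatrix}\Psi_1\\ \Psi_2\end{pmatrix}
=\begin{pmatrix}4\zeta q&4\zeta^2+s+2q^2+2q'\\-4\zeta^2-s-2q^2+2q'&-4\zeta q\end{pmatrix}
\begin{pmatrix}\Psi_1\\ \Psi_2\end{pmatrix}
$$

with $\Psi_1=\cos(\frac43\zeta^3+s\zeta)+O(\zeta^{-1})$ and $\Psi_2=-\sin(\frac43\zeta^3+s\zeta)+O(\zeta^{-1})$ as $\zeta\to\pm\infty$. Then

$$
K^{\rm PII}(x,y;s)=\frac{\Psi_1(x)\Psi_2(y)-\Psi_2(x)\Psi_1(y)}{\pi(x-y)}. \tag{A.2}
$$

*Proof of Theorem 1.1(c).* The space $\mathcal H_{1,0}$ is the Paley–Wiener space of exponential type $1$, which gives the sine kernel. For the other two limits, part (b) allows us to use any convenient potential.

For $V=2x^2$ and $x_0=1$ we have $\alpha=3/2$ and $\varepsilon=\frac12N^{-2/3}$. With $n=N$, the left side of (1.4) tends to $K^{\rm Ai}(x,y)$ by the classical edge limit of the Gaussian ensemble [18]. Since $v_s(z)=v_0(z-s)+O(1)$ for $\alpha=3/2$, the space $\mathcal H_{3/2,s}$ is the translate of $\mathcal H_{3/2,0}$ by $s$.

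For $V=x^4/4-x^2$ we have $\psi=x^2\sqrt{4-x^2}/(2\pi)$ and $\{\varphi=0\}=[-2,2]$. At $x_0=0$ this gives $\alpha=3$ and $\varepsilon=N^{-1/3}$, and Lemma 3.2 gives $w_\pm=\frac12$. For this potential, the main theorem of [7] states that if $n^{2/3}(n/N-1)\to t$, then locally uniformly

$$
(4/n)^{1/3}K_{n,N}\big((4/n)^{1/3}x,\,(4/n)^{1/3}y\big)\longrightarrow K^{\rm PII}(x,y;2^{-1/3}t).
$$

Comparison with (1.4), where $s=t/2$, gives the formula for $\mathbb K_{3,s}$. ∎
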